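\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\w}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Hurwitz lattice sphere packings with a nearly cubic gain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give two lower bounds for the density of the best Hurwitz lattice sphere packing in dimension $4m$. The first is explicit, holds for every $m\ge2$, and exceeds Vance's bound by a factor greater than $m-1$. The second is $m^{3-o(1)}2^{-4m}$ and holds for every large $m$. It exceeds the best published bound for arbitrary sphere packings in these dimensions by a factor $m^{1-o(1)}$.
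\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta_n$ be the largest density of a packing of $\R^n$ by congruent balls, and let $\Delta_{n,L}$ be the largest density when the centers form a lattice. A lattice $\Lambda$ with covolume $\det(\Lambda)$ and minimal distance $\|\Lambda\|$ gives a packing of density
\[
\Delta(\Lambda)=\frac{\omega_n\|\Lambda\|^n}{2^n\det(\Lambda)},
\]
where $\omega_n$ is the volume of the unit ball. Let $\h$ denote the real quaternions, $\h_\Q$ the rational quaternions, and $\w=\Z[\mathbf i,\mathbf j,\frac{1+\mathbf i+\mathbf j+\mathbf k}2]$ the Hurwitz order. A \emph{Hurwitz lattice} is a lattice in $\h^m$ stable under left multiplication by $\w$. We write $\Delta_{4m,\w}$ for the supremum of the densities of such lattices, so that $\Delta_{4m,\w}\le\Delta_{4m,L}\le\Delta_{4m}$.

The Minkowski--Hlawka bound $\Delta_{n,L}\ge 2^{1-n}$ was improved by a factor of order $n$ by Rogers \cite{Ro}, and the constant was raised by Davenport and Rogers \cite{DR} and by Ball \cite{B}. Vance \cite{Va} used the $24$ units of $\w$ to show that, for $m\ge2$,
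\begin{equation}\label{eq:vance}
\Delta_{4m,\w}\ge\frac{24m\,\zeta(4m)}{e(1-e^{-m})}\,2^{-4m}.
\end{equation}
Venkatesh \cite{Ve} gained a factor $\log\log n$ in special dimensions from cyclotomic symmetry, and his method was extended to division algebras in \cite{G,GS}. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} reached the order $n\log n\,2^{-n}$ with non-lattice packings. Klartag \cite{K} then proved $\Delta_{n,L}\ge cn^22^{-n}$, and Rezvyakova \cite{Re} showed that his argument gives $c=1/(2e)-o(1)$. The best published bound has order $n^2\log\log n\,2^{-n}$. It is due to Abuya, Gargava and Zhao \cite{AGZ} for a sparse set of dimensions, and to Gargava, Gr\"obner and Simkin \cite{GGS} for all large dimensions.

We strengthen \eqref{eq:vance} in two ways, keeping both the Hurwitz structure and the freedom to choose $m$. First, for every $m\ge2$,
\begin{equation}\label{eq:explicit}
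\Delta_{4m,\w}\ge\frac{24\,\zeta(4m)(m-1)(2m+1)^2}{e(4m+1)}\,2^{-4m}.
\end{equation}
This is more than $m-1$ times the right side of \eqref{eq:vance}. It has no error term, and asymptotically it is three times Rezvyakova's bound. Second, for all sufficiently large $m$,
\begin{equation}\label{eq:cubic}
\Delta_{4m,\w}\ge m^3e^{-300\sqrt{\log m}}\,2^{-4m}.
\end{equation}
Thus the upper bound $\Delta_{n,L}\le n^2(\log n)^{O(1)}2^{-n}$, conjectured by Venkatesh according to \cite{AGZ}, fails already for Hurwitz lattices.

Both proofs use Klartag's randomly moving ellipsoid. As in \cite{Ve,AGZ}, a whole orbit of a symmetry group counts as a single obstruction. For \eqref{eq:cubic} we let a group $G$ of order $m^{1-o(1)}$ act on the lattice, fixing a subspace of dimension $m^{1-o(1)}$, and we move the ellipsoid only in that subspace. The gain is $|G|$ times the square of its dimension. The difficulty is to exclude short vectors in special subspaces. Following \cite{GGS}, we do this by rescaling the components of a glued lattice and comparing covolumes. Where \cite{GGS} uses cyclic groups, we use Ol'shanskii's groups with small abelian subgroups \cite{O}, and we need covolume estimates for one-sided ideals of quaternionic group rings.

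Section 2 contains an exact form of Klartag's argument, a mean value theorem and the covolume estimates. Section 3 proves \eqref{eq:explicit} and \eqref{eq:cubic}, and Section 4 discusses what remains open. Throughout, $\phi(x)=x\log(1/x)$ with $\phi(0)=0$. Implied constants and the constant $c>0$ are absolute.

\section{Properties of Hurwitz lattices and group rings}

A \emph{Hermitian ellipsoid} in $\h^k$ is a set $\{y:\langle Ay,y\rangle<1\}$, where $A$ is positive definite and commutes with left multiplication by $\h$. For $k\ge2$ put
\[
c_k=\frac{(k-1)(2k+1)^2}{e(4k+1)}.
\]
Our first theorem uses the process of \cite{K}. We normalize its increments at the current ellipsoid and make them traceless, which removes the error terms.

\begin{theorem}\label{thm:ell}
Let $k\ge2$, and let $Y$ be a random locally finite subset of $\h^k\setminus\{0\}$ with $\E\,\#(Y\cap B)\le\lambda\vol(B)$ for all Borel sets $B$. If $v<c_k/\lambda$, then some realization of $Y$ is disjoint from a Hermitian ellipsoid of volume greater than $v$.
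\end{theorem}

\begin{proof}
Let $\mathcal S$ be the space of traceless self-adjoint $\h$-linear operators, with inner product $\frac14\tr_\R(XX')$. Its dimension is $D=(k-1)(2k+1)$. Let $W$ be a standard Brownian motion in $\mathcal S$, independent of $Y$. For a unit vector $u$ we have $\langle Xu,u\rangle=\frac14\tr_\R(XP_u)$, where $P_u$ is the projection onto $\h u$. So this functional on $\mathcal S$ has squared norm $1-1/k$.

Start from a ball of small volume $v_0$, and condition on its closure missing $Y$. The hypothesis then holds with $\lambda'=\lambda/(1-\lambda v_0)$. Fix a small $\varepsilon>0$. Call $y\in Y$ a \emph{contact} if $\langle Ay,y\rangle=1$. We move $A$ in phases. If a phase starts at $A_*$, let $\pi$ be the orthogonal projection of $\mathcal S$ onto
\[
\{X:\langle XA_*^{1/2}y,A_*^{1/2}y\rangle=0\text{ for every contact }y\},
\]
and let $dA=A_*^{1/2}\pi(dW)A_*^{1/2}$. The phase ends when a new contact appears or when $\|A_*^{-1/2}AA_*^{-1/2}-I\|_{\rm op}=\varepsilon$.

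Contacts persist, and the ellipsoid always misses $Y$. The functional $A\mapsto\langle Ay,y\rangle$ of a new contact is linearly independent of the earlier ones, so only boundedly many phases end with a contact. Every other phase lasts at least until the increment of $W$ leaves a fixed ball. Hence the process is defined for all times.

Let $K_t$ be the number of contacts and $v_t$ the volume at time $t$. Apply It\^o's formula to $-\frac12\log\det_\R A$. The martingale part has bounded variance rate, and the drift is at least $(1+\varepsilon)^{-2}\operatorname{rank}\pi$. Therefore
\begin{equation}\label{eq:drift}
\E\log v_T\ge\log v_0+(1+\varepsilon)^{-2}\int_0^T(D-\E K_t)\,dt.
\end{equation}

Given $Y$ and $y\in Y$, the process $q_t=\langle A_ty,y\rangle$ is a positive local martingale with $d[q]_t\le\theta q_t^2\,dt$, where $\theta=(1-1/k)(1-\varepsilon)^{-2}$. Let $X$ be a Brownian motion with drift $1/2$, and let $X^*$ be its running maximum. By a time change, $y$ is a contact at time $t$ with probability at most $\mathbb P(X^*_{\theta t}\ge\log q_0)$. The points with $\log q_0\le z$ fill a ball of volume $v_0e^{2kz}$, so $\E K_t\le\lambda'v_0\,\E e^{2kX^*_{\theta t}}$.

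We have $\E e^{2kX_s}=e^{k(2k+1)s}$, and tilting by $e^{2kX_s}$ changes the drift to $2k+\frac12$. Under the tilted law, time reversal shows that $X_s^*-X_s$ is dominated by an exponential variable of rate $4k+1$. With $\kappa=(4k+1)/(2k+1)$ we get
\[
\E K_t\le\kappa\lambda'v_0\exp\bigl(Dt/(1-\varepsilon)^2\bigr).
\]
Choose $T$ with $v_0e^{DT}=D/(\kappa\lambda')$. As $\varepsilon\to0$, the resulting lower bound in \eqref{eq:drift} tends to at least $\log(D/(e\kappa\lambda'))=\log(c_k/\lambda')$. Finally let $v_0\to0$.
\end{proof}

For the rest of this section, $G$ is a finite group in which $x^7=1$ for all $x$. Put $g=|G|$ and $\A=\h_\Q[G]$. The irreducible representations of $G$ are monomial, and their nonzero entries can be taken to be seventh roots of unity. Hence $\Q[G]$ is the sum of $\Q$ and of matrix algebras over $\Q(\zeta_7)$. The prime $2$ has odd local degree in $\Q(\zeta_7)$, so $\h_\Q\otimes\Q(\zeta_7)$ is a division algebra. (This is the reason for choosing $7$.) Thus
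\[
\A=\bigoplus_\rho M_{N_\rho}(D_\rho),
\]
where $D_\rho=\h_\Q$ for the trivial representation and $D_\rho=\h_\Q\otimes\Q(\zeta_7)$ otherwise. A right ideal $J$ consists of the matrices whose columns lie in prescribed right subspaces $W_\rho\subseteq D_\rho^{N_\rho}$.

Let $V$ be a finitely generated left $\A$-module containing $\A^2$. Then $V=\bigoplus M_{N_\rho\times t_\rho}(D_\rho)$ with $t_\rho>N_\rho$. The \emph{type} of $v\in V$ is the smallest right ideal $J$ with $v\in JV$. It records the column spaces of $v$. Since the maps below commute with $\A$, they preserve types. The next theorem is a Siegel--Rogers formula; compare \cite{G,GGS,Ho}.

\begin{theorem}\label{thm:mean}
Let $L\subset V$ be a full $\w[G]$-stable lattice, and fix a Euclidean metric on $V_\R$. There is a random $\w[G]$-stable lattice $\Lambda\subset V_\R$ with $\det(\Lambda)=\det(L)$ such that, for all right ideals $J\neq0$ and all Borel functions $f\ge0$,
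\[
\E\sum_{v\in\Lambda\text{ of type }J}f(v)\le\frac1{\det(L\cap JV)}\int_{JV_\R}f.
\]
If $G$ is trivial and $V=\h_\Q^m$, then for the sum over primitive vectors the right side may be divided by $\zeta(4m)$.
\end{theorem}

\begin{proof}
We use Weil's theorem that $SL_t(D)$ has Tamagawa number one for every division algebra $D$ over a number field and every $t\ge1$ \cite[Theorem 3.3.1]{W}. Let $\mathbf G=\prod SL_{t_\rho}(D_\rho)$, regarded as a $\Q$-group acting on $V$ on the right. Choose $h=(h_\infty,h_f)$ in $\mathbf G(\Q)\backslash\mathbf G(\mathbb A)$ according to Tamagawa measure, and put
\[
\Lambda=\{vh_\infty:v\in V,\ vh_f\in\widehat L\},\qquad \widehat L=L\otimes\widehat\Z.
\]
This lattice is $\w[G]$-stable and has the same covolume as $L$.

Since $t_\rho>\dim W_\rho$, the vectors of type $J$ form a single $\mathbf G(\Q)$-orbit. The stabilizer is the semidirect product of a vector group with $\prod SL_{t_\rho-\dim W_\rho}(D_\rho)$, so it too has Tamagawa number one. The translation invariant volume form on $JV$ is $\mathbf G$-invariant. Unfolding therefore expresses the expectation as the integral of $f\otimes1_{\widehat L}$ over an adelic orbit in $JV\otimes\mathbb A$, against the Tamagawa measure of that vector space. The integral over the whole space is the stated bound. For primitive vectors, replace $\widehat L$ by $\prod_p(L_p\setminus pL_p)$, which has relative measure $1/\zeta(4m)$.
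\end{proof}

To use this theorem we need lower bounds for covolumes. Give $\h[G]$ the metric in which it is the orthogonal sum of the copies $x\h$ of $\h$.

\begin{definition}
For a lattice $\Lambda$ of rank $4r$ put $F(\Lambda)=\frac12\log(2^r\det(\Lambda))$. For a right ideal $J\subseteq\A$, let $|J|$ be its dimension over $\h_\Q$, let $\alpha=|J|/g$, and put
\[
F(J)=F(J\cap\w[G]),\qquad\Sigma(J)=F(J)-g\phi(\alpha).
\]
\end{definition}

The function $F$ is additive over orthogonal sums and vanishes on $\w$. Multiplying squared lengths by $a$ increases it by $r\log a$.

For a central subgroup $C$, let $e_C$ be the average of its elements. We regard $J^C=Je_C$ as a right ideal of $\h_\Q[G/C]$. If $|C|=7$, put
\[
j_C=\tfrac16\bigl(|J|-7|J^C|\bigr).
\]
This is an integer, because $6$ divides $|J|-|J^C|$. For a central subgroup $Z$ we have $\sum_C(7e_C-1)=|Z|e_Z-1$, where $C$ runs over the subgroups of $Z$ of order $7$. Taking traces on $J$ gives
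\begin{equation}\label{eq:sumj}
6\sum_{C\le Z}j_C=|J|-|Z|\,|J^Z|.
\end{equation}

\begin{theorem}\label{thm:height}
Let $J$ be a right ideal of $\A$.
\begin{enumerate}
\item[(a)] $\Sigma(J)\ge0$.
\item[(b)] If $C$ is central of order $7$ and $j_C\ge0$, then $\Sigma(J)\ge\Sigma(J^C)+(\log7-1)j_C$.
\item[(c)] If $G$ is abelian and $J^G=0$, then $\Sigma(J)\ge\frac13\log(|J|+1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose a lattice $L$ is an orthogonal sum of blocks congruent to $\Lambda_0$. Let $U$ be a rational subspace of real dimension $4r$, a fraction $a$ of the total dimension, which is invariant under a group of isometries permuting the blocks transitively. Suppose $U$ projects isomorphically onto the span of a set $X$ of blocks. Let $P_X$ be the compression to this span of the orthogonal projection onto $U$. The projection of $U$ onto the span has Jacobian $\det(P_X)^{1/2}$ and carries $L\cap U$ into $L$. By transitivity, the eigenvalues of $P_X$ have mean $a$. The inequality of arithmetic and geometric means gives
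\begin{equation}\label{eq:had}
F(L\cap U)\ge|X|F(\Lambda_0)-\tfrac14\log\det P_X\ge|X|F(\Lambda_0)+r\log(1/a).
\end{equation}
A suitable $X$ exists whenever the blocks span lines over a division algebra and $U$ is a subspace over that algebra. Taking the blocks $x\w$, permuted by right translations, proves (a).

For (b), let $J'=J(1-e_C)$, $r_0=|J^C|$ and $r_1=|J'|$. Put $\alpha_0=7r_0/g$ and $\alpha_1=7r_1/(6g)$. Then
\[
j_C=\frac{r_1}6-r_0=\frac g7(\alpha_1-\alpha_0).
\]
The kernel of $e_C$ in $\w[G]$ is an orthogonal sum of blocks $\w\otimes A_6$, one for each coset of $C$, where $A_6$ is the root lattice. Each block has $F=\log7$ and spans a line over $\h_\Q\otimes\Q(\zeta_7)$. By \eqref{eq:had},
\[
F(J')\ge\frac{r_1}6\log7+\frac{6g}7\phi(\alpha_1).
\]
The projection of $\w[G]$ by $e_C$ is $\w[G/C]$ with squared lengths divided by $7$. Hence $F(J)\ge F(J')+F(J^C)-r_0\log7$, and so
\[
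\Sigma(J)\ge\Sigma(J^C)+j_C\log7-g\bigl[\phi(\alpha)-\tfrac17\phi(\alpha_0)-\tfrac67\phi(\alpha_1)\bigr].
\]
Here $\alpha=\frac17\alpha_0+\frac67\alpha_1$. As a function of $(\alpha_0,\alpha_1)$, the bracket is convex and homogeneous of degree one, and it vanishes on the diagonal. It is therefore at most $(\alpha_1-\alpha_0)\phi(6/7)\le(\alpha_1-\alpha_0)/7=j_C/g$. This proves (b).

For (c), assume $J\ne0$. By \eqref{eq:sumj} with $Z=G$, some $j_C$ is positive, hence at least $1$. Then $|J|+1\le7(|J^C|+j_C)\le7^{j_C}(|J^C|+1)$. Since $\log7-1>\frac13\log7$, the claim follows from (b) by induction on $|G|$.
\end{proof}

Equality holds in (a) when $J$ is the space of vectors fixed by a subgroup. The next theorem shows that a small ideal close to equality is nearly fixed by part of the center.

\begin{theorem}\label{thm:stab}
Let $Z$ be a central subgroup of order $Q$ containing all commutators of $G$. Suppose all abelian subgroups of $G$ have order at most $Q^2$. If $0<\alpha\le1/(2Q^2)$, then either $\Sigma(J)\ge c|J|$, or $j_C\le-|J|/2$ for some $C\le Z$.
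\end{theorem}

\begin{proof}
Put $r=|J|$. We view $\h[G]$ as a right $\h$-space with Hermitian product $h(a,b)=\sum\bar a_xb_x$. The orthogonal projection $P$ onto $J_\R$ commutes with right multiplications. So the vectors $u_x=\alpha^{-1/2}Px=u_1x$, for $x\in G$, have unit length, and $\alpha\sum_xu_xh(u_x,w)=w$ for $w\in J_\R$. Writing $c_{xy}=h(u_x,u_y)$, we have
\begin{equation}\label{eq:frame}
\sum_zc_{xz}c_{zy}=c_{xy}/\alpha,\qquad\sum_y|c_{xy}|^2=1/\alpha.
\end{equation}

We choose a basis $u_{x_1},\dots,u_{x_r}$ of $J_\R$ by determinantal sampling, as in \cite{HKPV}. After $i$ choices, pick $x$ with probability $\alpha\,d(x)^2/(r-i)$, where $d(x)$ is the distance from $u_x$ to the $\h$-span of the vectors already chosen. These probabilities sum to one. An initial segment $x_1,\dots,x_i$ then has probability
\[
\frac{\alpha^i\,\delta(x_1,\dots,x_i)}{r(r-1)\cdots(r-i+1)},
\]
where $\delta$ is the product of the successive squared distances. The number $\delta$ is also the product of the eigenvalues of the quaternionic Gram matrix. It is thus symmetric, and the sequence is exchangeable. Gram--Schmidt gives $\delta(x,y)=1-|c_{xy}|^2$ and
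\[
\delta(x,y,z)=1-|c_{xy}|^2-|c_{yz}|^2-|c_{zx}|^2+2T_{xyz},\qquad T_{xyz}=\operatorname{Re}(c_{xy}c_{yz}c_{zx}).
\]

Let $1+\xi_1,\dots,1+\xi_r$ be the eigenvalues of the full Gram matrix, so that $\xi_i>-1$ and $\sum\xi_i=0$. The first inequality in \eqref{eq:had} gives
\[
\Sigma(J)\ge\sum_i\bigl(\xi_i-\log(1+\xi_i)\bigr)\ge\sum_i\frac{\xi_i^2}{2(2+\xi_i)}.
\]
By \eqref{eq:frame},
\[
\Phi:=\E\sum\xi_i^2=\alpha^2\sum_{x,y}|c_{xy}|^2(1-|c_{xy}|^2)\le r,
\]
and
\[
\E\sum\xi_i^3=\alpha^3\sum_{x,y,z}\delta(x,y,z)T_{xyz}\le3r.
\]
In the last sum, the term $1$ of $\delta$ contributes $r$. The next three terms contribute at most $0$, because $\sum_zT_{xyz}=|c_{xy}|^2/\alpha$. The last contributes at most $2r$, because $T_{xyz}^2\le|c_{xy}|^2|c_{yz}|^2$. Cauchy--Schwarz now yields $\Phi^2\le2\Sigma(J)(2\Phi+3r)\le10r\,\Sigma(J)$.

Let $H=\{x\in G:1-|c_{1x}|^2\le10^{-8}\}$. If $|H|\le Q^2$, then $\sum_{x\notin H}|c_{1x}|^2\ge1/(2\alpha)$. By translation invariance $\Phi\ge10^{-8}r/2$, and the first alternative holds.

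Otherwise $H$ contains two elements that do not commute. They generate a group $K$ of order $343$ whose commutator subgroup $C\le Z$ has order $7$. Let $\Pi$ be the projection onto $u_1\h$. Each of the two generators moves $\Pi$ by at most $10^{-4}$ in operator norm, so the average of $\Pi$ under $K$ lies within $0.035$ of $\Pi$. The top eigenspace of this average is therefore a $K$-stable line $w\h$, with $|w|=1$ and $|h(w,u_1)|^2\ge0.93$. Finite subgroups of $\h^\times$ of odd order are cyclic, so $C$ fixes $w$. Thus $|J^C|=g\alpha|u_1e_C|^2\ge0.93r$, which gives the second alternative.
\end{proof}

We also need to know that there are not too many ideals. The following crude count is in the spirit of Schmidt \cite{S}.

\begin{theorem}\label{thm:count}
If $0<r<g$ and $r'=\min(r,g-r)$, then $\sum_{|J|=r}e^{-96F(J)}\le g^{O(r')}$.
\end{theorem}

\begin{proof}
The orthogonal complement $J^\perp$ is a right ideal, and the dual of $\w[G]$ is $\w[G](1+\mathbf i)$. For any lattice $L$ and rational subspace $U$ we have $\det(L\cap U^\perp)=\det(L)\det(L^*\cap U)$. This gives $F(J^\perp)=F(J)$. So it suffices to prove the bound $g^{O(r)}$, and we may assume $g\ge7$.

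Use fixed $\Z$-bases of $\w$ and $\w\otimes\Z[\zeta_7]$ to identify $D_\rho^{N_\rho}$ with $\Q^{d_\rho}$, where $4\le d_\rho\le24N_\rho$. For a subspace $W\subseteq\Q^d$, put $H(W)=\det(W\cap\Z^d)\ge1$. In monomial bases, the map $\A\to\bigoplus M_{N_\rho}(D_\rho)$ sends $\w[G]$ to integral points and has operator norm $g^{O(1)}$. Hence
\[
\prod_\rho H(W_\rho)^{N_\rho}\le g^{O(r)}e^{2F(J)},\qquad\text{so}\qquad e^{-96F(J)}\le g^{O(r)}\prod_\rho H(W_\rho)^{-2d_\rho}.
\]
By Minkowski's second theorem, a subspace $W$ of dimension $w$ is spanned by integer vectors whose lengths have product at most $w^{w/2}H(W)$. Also $\sum_{x\in\Z^d\setminus0}|x|^{-2d}\le2\cdot3^d$. Therefore
\[
\sum_{\dim W=w}H(W)^{-2d}\le\bigl(2(3w)^d\bigr)^w.
\]
The dimensions $w_\rho=\dim_\Q W_\rho$ satisfy $\sum N_\rho w_\rho=4r$. There are at most $(g+1)^{4r}$ choices for them, and each choice contributes $g^{O(r)}$.
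\end{proof}

\section{Two lower bounds for the Hurwitz lattice packing density}

If a Hermitian ellipsoid of volume $v$, with matrix $A$, contains no nonzero point of a Hurwitz lattice $\Lambda$, then $A^{1/2}\Lambda$ is a Hurwitz lattice of density at least $2^{-4m}v/\det(\Lambda)$. The explicit bound follows quickly from this observation.

\begin{theorem}\label{thm:explicit}
For every $m\ge2$ we have $\Delta_{4m,\w}\ge24\,\zeta(4m)\,c_m2^{-4m}$, which is \eqref{eq:explicit}.
\end{theorem}

\begin{proof}
Take $\Lambda$ from Theorem \ref{thm:mean} with $G$ trivial and $L=\w^m$. Form $Y$ by choosing one vector uniformly from each $\w^\times$-orbit of primitive vectors. The orbits have $24$ elements, so Theorem \ref{thm:ell} applies with $\lambda^{-1}=24\zeta(4m)\det(L)$. A Hermitian ellipsoid is convex and invariant under $\w^\times$. If it misses $Y$, it therefore misses $\Lambda\setminus\{0\}$.
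\end{proof}

For \eqref{eq:cubic}, let $m$ be large; the symbols $o(\cdot)$ and $\sim$ refer to $m\to\infty$. Put
\[
s=\bigl\lceil2\sqrt{\log_7m}\,\bigr\rceil,\qquad Q=7^s,\qquad q=Q^{20},\qquad\nu=Q^5.
\]
Note that $Q=m^{o(1)}$ and $\log m=o(Q)$. Choose $d$ so that $g=7^dQ$ satisfies $Q^{50}g\le m<7Q^{50}g$. Write
\[
m=tg+kq+\ell,\qquad t=\lfloor(1-Q^{-4})m/g\rfloor,\qquad0\le\ell<q.
\]
Then
\begin{equation}\label{eq:sizes}
tg\sim m,\qquad kq\sim Q^{-4}m,\qquad k\ge Q^{25}g.
\end{equation}

\subsection*{The group}
We follow Ol'shanskii \cite{O}. A random alternating map $b:\F_7^d\times\F_7^d\to\F_7^s$ vanishes on a given $s$-dimensional subspace with probability $7^{-s^2(s-1)/2}$. There are at most $7^{ds}$ such subspaces, and $s(s-1)>2d$, so we can fix a map $b$ that vanishes on none of them. Let $G=\F_7^d\times\F_7^s$ with the product
\[
(x,z)(x',z')=(x+x',\,z+z'+b(x,x')),
\]
and let $Z=0\times\F_7^s$. Then $G$ has order $g$ and exponent $7$, and it satisfies the hypotheses of Theorem \ref{thm:stab}.

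Put $M=G/Z$, and let $\widehat M$ be its character group. For a right ideal $J$, the ideal $J^Z$ corresponds to a Galois stable set $S\subseteq\widehat M$ with $|S|=|J^Z|$. Such a set is a union of punctured lines, possibly together with the trivial character. Put $\beta=|S|/|M|$. Let $\gamma=1$ if $S$ contains the trivial character, and $\gamma=0$ otherwise.

We next choose subgroups $B_1,\dots,B_k$ of $\widehat M$, each of order $q$, with two properties. Write $u_i=|S\cap B_i|$.
\begin{enumerate}
\item[(S1)] Each nontrivial character lies in between $\frac12kq/|M|$ and $2kq/|M|$ of the $B_i$.
\item[(S2)] For every Galois stable $S$,
\[
\sum_i(u_i-\beta q)^2\le6k\bigl(12q\beta(1-\beta)+(\gamma-\beta)^2\bigr).
\]
\end{enumerate}

Independent uniform choices work. Property (S1) holds with probability $1-o(1)$ by Chernoff's inequality. For (S2), put $p=(q-1)/(|M|-1)$, so that $\E u_i=\beta q+(\gamma-\beta)(1-p)$. The events that two distinct lines lie in $B_i$ are negatively correlated. Applying this to $S$ and to its complement gives $\operatorname{Var}u_i\le6q\min(\beta,1-\beta)$. So the variables $(u_i-\beta q)^2/q^2$, which lie in $[0,1]$, have total mean at most
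\[
\mu=kq^{-2}\bigl(12q\beta(1-\beta)+(\gamma-\beta)^2\bigr).
\]
By Chernoff's inequality their sum exceeds $6\mu$ with probability at most $2^{-6\mu}$. If $j=\min(|S|,|M|-|S|)\ge1$, then $\mu\ge Q^5j$, and there are at most $2|M|^j$ such sets $S$. A union bound finishes the argument, since (S2) is trivial for $j=0$.

\subsection*{The lattice}
Let $M_i$ be the quotient of $M$ with character group $B_i$, and put
\[
L=\w[G]^t\oplus\bigoplus_{i=1}^k\w[M_i]\oplus\w^\ell,\qquad V=L\otimes\Q,
\]
where $G$ acts trivially on $\w^\ell$. This module has rank $m$ over $\w$. We change the standard metric as follows.
\begin{itemize}
\item In each copy of $\h[G]$, multiply squared lengths on the $Z$-fixed subspace by $e^{1/5}$. Then multiply all squared lengths in that copy by $e^{-1/(5Q)}$.
\item In each $\h[M_i]$, multiply squared lengths on the $G$-fixed line by $\nu$. Then multiply all squared lengths in that summand by $\nu^{-1/q}$.
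\end{itemize}
The new metric is invariant under $G$ and the unit quaternions, and $F(L)=0$.

For a right ideal $J$, the space $JV$ has quaternionic dimension $u=tg\alpha+\sum u_i+\ell\gamma$. Define
\[
E(J)=F(L\cap JV)-m\phi(u/m).
\]
We shall see that $e^{-2E(J)}$ bounds the expected number of short vectors of type $J$.

\begin{theorem}\label{thm:excess}
For large $m$, every right ideal $J\ne0,\A$ satisfies
\[
E(J)\ge\tfrac14t\,\Sigma(J)+k\min(\alpha,1-\alpha).
\]
Consequently $\sum_{J\ne0,\A}e^{-2E(J)}\le m^{-2}$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:height}(a) and (c),
\begin{equation}\label{eq:Ftotal}
F(L\cap JV)\ge tg\phi(\alpha)+t\Sigma^*+\sum_i\bigl(u_i\log(q/u_i)+R_i\bigr),
\end{equation}
where
\[
\Sigma^*=\Sigma(J)+\frac15\Bigl(|J^Z|-\frac{|J|}Q\Bigr),\qquad
R_i=\Bigl(\gamma-\frac{u_i}q\Bigr)\log\nu+\frac{1-\gamma}3\log(u_i+1).
\]
By \eqref{eq:sumj}, $\Sigma^*=\Sigma(J)-\frac6{5Q}\sum j_C$. The group $Z$ has fewer than $Q/6$ subgroups of order $7$, so Theorem \ref{thm:height}(a) and (b) give $\Sigma(J)\ge0.94\cdot\frac6Q\sum\max(j_C,0)$. Hence
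\begin{equation}\label{eq:star}
\Sigma^*\ge\frac12\Sigma(J)+\frac1Q\sum_{C\le Z}|j_C|,\qquad\text{and so}\qquad\Sigma^*\ge\frac{g|\alpha-\beta|}{6Q}.
\end{equation}
It is enough to prove $E(J)\ge\frac12t\Sigma^*+k\min(\alpha,1-\alpha)$.

\emph{Case 1: $\alpha\le1/(2Q^2)$.} Theorem \ref{thm:stab} and \eqref{eq:star} give $\Sigma^*\ge cg\alpha/Q$, after decreasing $c$. Put $s_i=u_i-\gamma$. Since $\beta\le Q\alpha$, (S1) gives $\sum s_i\le2kqQ\alpha$. By subadditivity of $\phi$ and \eqref{eq:sizes},
\begin{align*}
m\phi(u/m)&\le tg\alpha\log\frac m{tg\alpha}+\sum s_i\log m+\gamma(k+\ell)\log\frac mk\\
&\le tg\phi(\alpha)+2kq\alpha+\sum s_i\log m+\gamma k\bigl(\log(2Q^4q)+1\bigr).
\end{align*}
On the other hand, considering $s_i=0$ and $s_i\ge1$ separately,
\[
u_i\log(q/u_i)+R_i\ge\gamma\bigl(\log(q\nu)-1\bigr)-s_i\log m.
\]
As $\nu=Q^5$, the terms containing $\gamma$ make a nonnegative net contribution. Thus $E(J)\ge t\Sigma^*-6kqQ\alpha\log m$. By \eqref{eq:sizes}, $kqQ\alpha\log m=o(t\Sigma^*)$, and the claim follows.

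\emph{Case 2: $\alpha>1/(2Q^2)$.} Concavity gives $m\phi(u/m)\le u\log(1/\alpha)+m\alpha-u$. We split the right side among the summands of $L$. A summand of rank $n'$ that meets $JV$ in rank $a$ contributes
\[
a\log(1/\alpha)+n'\alpha-a\le a\log(n'/a)+\frac{(a-n'\alpha)^2}{n'\alpha}.
\]
So \eqref{eq:Ftotal} gives
\[
E(J)\ge t\Sigma^*+\sum R_i-\sum\frac{(u_i-\alpha q)^2}{\alpha q}-\ell\,\frac{(\gamma-\alpha)^2}\alpha.
\]
Put $\delta=|\alpha-\beta|$ and $\tau=1-\gamma\alpha$. Since $\alpha q\ge1$,
\[
q\beta(1-\beta)+(\gamma-\beta)^2=O(q\alpha\tau+q\delta).
\]
By (S2), the two subtracted terms are therefore $O(k\tau+Q^2kq\delta)$. By \eqref{eq:sizes} and \eqref{eq:star}, $Q^2kq\delta=O(t\Sigma^*/Q)$. Hence
\begin{equation}\label{eq:case2}
E(J)\ge(1-o(1))\,t\Sigma^*+\sum R_i-O(k\tau).
\end{equation}

If $\gamma=1$, then (S1) gives
\[
\sum R_i\ge\tfrac12k(1-\beta)\log\nu\ge\tfrac12k\tau\log\nu-o(t\Sigma^*).
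\]
Since $\tau=1-\alpha$ and $\nu\to\infty$, this suffices.

If $\gamma=0$ and $\beta<\alpha/2$, then $t\Sigma^*\ge tg/(24Q^3)$. The remaining terms of \eqref{eq:case2} are at least $-O(k\log Q)$, which is negligible in comparison.

If $\gamma=0$ and $\beta\ge\alpha/2$, then $\beta q\ge Q^{18}/4$. By (S2), all but $o(k)$ of the $u_i$ are at least $\beta q/2$. So
\[
\sum R_i\ge\bigl(\tfrac{18}3-5-o(1)\bigr)k\log Q,
\]
which again suffices. This proves the first assertion.

For the second, put $r'=\min(|J|,g-|J|)$. Then $g\phi(\alpha)\le r'\log g$ and $k\min(\alpha,1-\alpha)\ge Q^{25}r'$. Since $t\ge192$, we obtain $2E(J)\ge96F(J)+Qr'$. By Theorem \ref{thm:count} the sum is at most $2\sum_{r'\ge1}g^{O(r')}e^{-Qr'}$. This is less than $m^{-2}$ because $\log m=o(Q)$.
\end{proof}

We can now prove \eqref{eq:cubic}.

\begin{theorem}\label{thm:main}
For every sufficiently large $m$, some Hurwitz lattice in $\h^m$ has packing density at least $m^3e^{-300\sqrt{\log m}}\,2^{-4m}$.
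\end{theorem}

\begin{proof}
Let $\Lambda$ be the random lattice obtained from $L$ by Theorem \ref{thm:mean}. Define $R$ by $\pi eR^2=\sqrt2\,m$, and for $J\ne0$ put
\[
N(J)=\frac{\omega_{4u}R^{4u}}{\det(L\cap JV)}=\frac{(2m/e)^{2u}}{(2u)!}\,e^{-2F(L\cap JV)}\le e^{-2E(J)}.
\]
By Stirling's formula $N(\A)\sim(4\pi m)^{-1/2}$. Theorem \ref{thm:excess} therefore gives
\begin{equation}\label{eq:small}
\sum_{J\ne0,\A}N(J)\le m^{-2}\le N(\A)/g.
\end{equation}

Let $V_0$ be the $G$-fixed subspace of $V_\R$. Its quaternionic dimension is $k_0=t+k+\ell\ge k$. Write vectors as $(x,y)\in V_0^\perp\oplus V_0$. If $\gamma=0$, vectors of type $J$ have $y=0$. If $\gamma=1$, they have $y\neq0$, and $JV_\R\supseteq V_0$. By \eqref{eq:small}, with probability at least $1/2$ the lattice $\Lambda$ has no vector $(x,0)$ with $0<|x|<R$. We shall condition on this event. Consider the locally finite set
\[
Y=\Bigl\{\frac y{\sqrt{R^2-|x|^2}}:(x,y)\in\Lambda,\ |x|<R,\ y\ne0\Bigr\}\subset V_0.
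\]

Let $B\subseteq V_0$ be a Borel set, and let $J$ have $\gamma=1$. The set of $(x,y)\in JV_\R$ with $|x|<R$ and $y\in\sqrt{R^2-|x|^2}\,B$ has volume proportional to $\vol(B)$. When $B$ is the unit ball, this set is the ball of radius $R$. So, before conditioning, the expected number of vectors of type $J$ that give a point of $B$ is at most $N(J)\vol(B)/\omega_{4k_0}$.

A vector of type $\A$ has trivial annihilator in $\A$. Its $G$-orbit therefore consists of $g$ vectors of type $\A$, and they all give the same point of $Y$. Using \eqref{eq:small} for the other types, we see that after conditioning $Y$ satisfies the hypothesis of Theorem \ref{thm:ell} with
\[
\lambda=\frac{4N(\A)}{g\,\omega_{4k_0}}.
\]

Hence some realization of $Y$ misses a Hermitian ellipsoid $\{\langle Ay,y\rangle<1\}\subset V_0$ of volume at least $\omega_{4k_0}c_{k_0}g/(5N(\A))$. For this realization, the Hermitian ellipsoid
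\[
\{(x,y):|x|^2+\langle Ay,y\rangle<R^2\}
\]
contains no nonzero point of $\Lambda$, and its volume is at least $\frac15c_{k_0}g\det(\Lambda)$. We obtain a Hurwitz lattice of density at least $\frac15c_{k_0}g\,2^{-4m}$.

Finally, $c_{k_0}\ge k^2/4$ for large $m$, while $k\sim Q^{-24}m$ and $g>Q^{-50}m/7$. So the density is at least $c\,m^3Q^{-98}2^{-4m}$. Since $Q\le7e^{2.8\sqrt{\log m}}$ and $98\cdot2.8<300$, the theorem follows.
\end{proof}

\section{Remarks}

The two bounds serve different ranges. We have not optimized the constant $300$, and \eqref{eq:cubic} overtakes \eqref{eq:explicit} only in extremely large dimensions.

Theorem \ref{thm:ell} has a real analogue with the same proof. In $\R^n$, with inner product $\tr(XX')$, one has $D=(n-1)(n+2)/2$ and $\kappa=2(n+1)/(n+2)$. The drift and the growth rate of the number of contacts are both divided by $4$, so the constant is again $D/(e\kappa)$. Together with Siegel's mean value theorem this gives
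\[
\Delta_{n,L}\ge\frac{\zeta(n)(n-1)(n+2)^2}{2e(n+1)}\,2^{-n}\qquad(n\ge2),
\]
which is Rezvyakova's bound without its error term.

One would most like to know whether $2^{4m}\Delta_{4m,\w}$ grows faster than every power of $m$. We have not settled this, nor have we removed the factor $e^{-300\sqrt{\log m}}$. That factor comes from the abelian subgroups of $G$. The exponent $3$ is the limit of the present argument, whose gain is of order $|G|k_0^2$. Indeed $k_0\le m$, and Theorem \ref{thm:mean} requires $V$ to contain the regular representation, which forces $|G|\le m$. To go further along these lines one would need a mean value estimate for modules in which the multiplicities $t_\rho$ are much smaller than the degrees $N_\rho$.

\end{document}
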